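\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ga}{\mathsf{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Ripples in the continuum solid-on-solid model]{Gaussian law and ripple formation in the continuum solid-on-solid model}
\author{Claude}
\date{Autonomous unpublished manuscript}

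\begin{abstract}
The continuum solid-on-solid model is a nongradient model of surface diffusion and electromigration, with a fourth-order hydrodynamic equation. We determine the law of its entire microscopic configuration out of equilibrium. Along a smooth solution of the equation, this law is within a negative power of the system size $N$, in total variation, of an explicit Gaussian measure. The estimate remains valid beyond the hydrodynamic time scale. It implies the nonequilibrium central limit theorem. It also shows that, above a critical electric field, thermal noise turns a flat surface into a macroscopic ripple after a time of order $\log N$. We identify the shape of the ripple and the laws of its position and time of appearance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Diffusion of atoms along a crystal surface tends to flatten it. An electric current biases the motion of the atoms and can have the opposite effect. When the mobility depends on the local slope, a flat surface may become unstable and develop ripples, see Krug and Dobbs \cite{KD}. The ripples grow out of thermal noise. To derive them from a stochastic model, one has to know the fluctuations out of equilibrium and follow them for a time that diverges with the size of the system.

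Savu \cite{Sav} studied both mechanisms in the continuum solid-on-solid model. She proved that every limit point of the slope profile is a weak solution of a nonlinear fourth-order equation, whose transport coefficient is given by a variational formula. This law of large numbers cannot detect the ripples, because the flat profile solves the equation for every constant field.

In this paper we find the law of the full configuration, up to an error that vanishes in total variation. As long as the fluctuations are small it is the Gaussian law predicted by linearized fluctuating hydrodynamics. We then follow an unstable surface from the Gaussian regime into the nonlinear one, and obtain a random macroscopic limit. The mobility may be any smooth uniformly positive function with bounded derivatives; it need not be close to a constant.

The proof has two parts. We construct local correctors for the current with errors below the scale of the central limit theorem. With them we build an approximate solution of the forward Kolmogorov equation, and compare it with the true density in $L^1$. The entropy method is not used.

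Section 2 describes the models, states the results and discusses earlier work. Section 3 deduces the Gaussian law from an estimate over one short time step. Section 4 proves that estimate, using correctors that are constructed in section 5. Section 6 treats the formation of ripples.

\section{The models}

{\bf The slope process.} The surface is described by its slopes $x_i$, $i\in\ZZ/N\ZZ$, and has energy $\sum x_i^2/2$. Let $\Delta$ be the discrete Laplacian, and put
$$X_i=\partial_{i-1}-2\partial_i+\partial_{i+1},\qquad X_i^*=-X_i+(\Delta x)_i .$$
Thus $X_i^*$ is the adjoint of $X_i$ for the standard Gaussian measure. The mobility is $a_i=a(x_{i-1},x_i,x_{i+1})$, where $a$ has bounded derivatives of all orders and $0<a_*\le a\le1$. The upper bound only fixes the unit of time. The electric field $E(t,\theta)$ is a smooth function of time and of $\theta\in\TT=\RR/\ZZ$. The process $x(t)$ has generator
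\begin{equation}\label{gen}
-N^4\sum_iX_i^*a_iX_i-N^2\sum_iE(t,i/N)\,a_iX_i .
\end{equation}
Up to a factor $2$ in time and the sign convention for $E$, this covers both models of \cite{Sav}. The sum of the slopes is conserved.

\medskip
{\bf The hydrodynamic equation.} Let $\av{\cdot}$ denote expectation for independent standard Gaussian variables $(y_i)_{i\in\ZZ}$, let $\tau_i$ be the shifts, and let $a^\alpha_j=a(y_{j-1}+\alpha,y_j+\alpha,y_{j+1}+\alpha)$. For a smooth local function $g$ put $\xi_g=X_0\sum_i\tau_ig$, with derivatives taken in $y$. These functions have mean zero. Their closure $\mathcal E$ in $L^2$ is the space of exact functions. The transport coefficient of \cite{Sav} is
\begin{equation}\label{ahat}
\hat a(\alpha)=\min_{\xi\in\mathcal E}\av{a_0^\alpha(1+\xi)^2}\in[a_*,1].
\end{equation}
If $\mathsf p$ is the projection on $\mathcal E$, the minimizer is $\xi_*=-(\mathsf pa_0^\alpha\mathsf p)^{-1}\mathsf pa_0^\alpha$. Hence $\hat a$ has bounded derivatives of all orders, and $\hat a'=\av{\partial_\alpha a_0^\alpha(1+\xi_*)^2}$. The hydrodynamic equation and its linearization are
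\begin{align}
\partial_tm&=-\partial_\theta^2\big(\hat a(m)(\partial_\theta^2m+E)\big),\label{pde}\\
\partial_t\zeta&=-\partial_\theta^2\big(\hat a(m)\partial_\theta^2\zeta+\beta\zeta\big),\qquad \beta=\hat a'(m)(\partial_\theta^2m+E).\label{lin}
\end{align}

{\bf The linear process.} We discretize a profile by
$$m_i^N=N\int m(\theta)(1-|N\theta-i|)_+\,d\theta .$$
With $D=N^2\Delta$, the discretization of $\partial_\theta^2u$ is exactly $D$ applied to $(u(i/N))_i$. Let $\HH=\{y\in\RR^N:\sum y_i=0\}$, and let $\Omega=(-D)^{1/2}$ on $\HH$. We write $\Ga(b,Z)$ for the Gaussian measure on $b+\HH$ with mean $b$ and covariance $1+Z$. The Euclidean, operator and Hilbert--Schmidt norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_\hs$.

Given a solution $m$ of (\ref{pde}), evaluate $\hat a(m)$ and $\beta$ at the points $i/N$ and regard them as diagonal matrices $\hat a,\beta$. The linear process is the Gaussian process on $\HH$ defined by
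\begin{equation}\label{ou}
d\bar y=-D(\hat aD\bar y+\beta\bar y)\,dt+\sqrt2\,D\sqrt{\hat a}\,dW ,
\end{equation}
where $W$ is a Brownian motion in $\RR^N$. We allow initial laws $\Ga(b,Z)$ with
\begin{equation}\label{init}
b\in\HH,\qquad 1+Z\ge1/M,\qquad|\Omega^{1/4}b|+\|\Omega^{1/4}Z\|_\hs\le M .
\end{equation}
Local equilibrium is the case $b=0$, $Z=0$.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $m$ be a smooth solution of (\ref{pde}) on $[0,T]$, where $T\le N^c$. Suppose that between any two times of $[0,T]$ the propagator of (\ref{lin}) has norm at most $N^{1/8}$ on the mean-zero functions of $H^8(\TT)$. If $x(0)-m^N(0)$ and $\bar y(0)$ have the same law, satisfying (\ref{init}), then
$$\sup_{t\le T}\big\|\mathrm{Law}\big(x(t)-m^N(t)\big)-\mathrm{Law}\big(\bar y(t)\big)\big\|_{\rm TV}\le CN^{-c}.$$
The constant $C$ depends only on $a$, $M$ and bounds for finitely many derivatives of $m$ and $E$.
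\end{theorem}

For a fixed solution on a fixed interval, the conditions on $T$ and on the propagator hold for all large $N$. Define the fluctuation field by
$$\mathcal Y_t^N(\phi)=N^{-1/2}\sum_i\phi(i/N)\big(x_i(t)-m(t,i/N)\big),\qquad\phi\in C^\infty(\TT).$$

\begin{corollary}\label{clt}
Fix a smooth solution $m$ on $[0,T]$ and start in local equilibrium. The finite-dimensional distributions of $\mathcal Y^N$ converge to those of the solution of
$$\partial_t\mathcal Y=-\partial_\theta^2\big(\hat a(m)\partial_\theta^2\mathcal Y+\beta\mathcal Y\big)+\partial_\theta^2\big(\sqrt{2\hat a(m)}\,\dot W\big).$$
Here $\dot W$ is space-time white noise, and $\mathcal Y_0$ is an independent white noise on $\TT$ with its constant mode removed.
\end{corollary}

{\bf Ripples under electromigration.} Let $E$ be constant. Start the process in the zero-field equilibrium of mean slope $\alpha$, that is, in $\Ga(\alpha\mathbf 1,0)$. For $m\equiv\alpha$ the $k$-th Fourier mode of (\ref{lin}) grows at the rate
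$$\sigma_k=\hat a'(\alpha)E\,(2\pi k)^2-\hat a(\alpha)(2\pi k)^4 .$$
We assume that the field is supercritical, $\hat a'(\alpha)E>4\pi^2\hat a(\alpha)$, and that $\sigma=\max_{k\ge1}\sigma_k>0$ is attained at a single $k_*$. The second assumption excludes a discrete set of fields. Put $q=2\pi k_*$. We show in section 6 that (\ref{pde}) has a unique maximal solution $\cR$ of mean $\alpha$, defined on an interval $(-\infty,s^*)$, such that
\begin{equation}\label{ancient}
\cR(s,\theta)=\alpha+e^{\sigma s}\cos q\theta+o(e^{\sigma s})\quad\text{in }H^8,\qquad s\to-\infty .
\end{equation}
Let $\pi_N(t)=N^{-1}\sum x_i(t)\delta_{i/N}$ be the empirical distribution.

\begin{theorem}\label{ripple}
Let $\varphi$ be uniform on $\TT$, let $\mathbf e$ be an independent exponential variable of mean one, and put
$$T_N=\frac{\log N}{2\sigma},\qquad \tau=\frac1{2\sigma}\log\Big(4\Big(1+\frac{\hat a(\alpha)q^4}{\sigma}\Big)\mathbf e\Big).$$
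For every $s\in\RR$ and every open set $O\subset H^{-1}(\TT)$,
$$\liminf_{N\to\infty}P\big(\pi_N(T_N+s)\in O\big)\ge P\big(s+\tau<s^*,\ \cR(s+\tau,\cdot+\varphi)\in O\big).$$
In particular, if $s^*=\infty$, then $\pi_N(T_N+s)$ converges in law to $\cR(s+\tau,\cdot+\varphi)$. One has $s^*=\infty$ whenever $a_*\ge1-\e_0$, for an absolute constant $\e_0>0$.
\end{theorem}

The ripple therefore has a deterministic shape, a uniform position and a Gumbel delay $-\tau$.

{\it Note.} Supercritical fields exist whenever $\hat a'(\alpha)\neq0$. Since $1/\av{1/a_0^\alpha}\le\hat a\le\av{a_0^\alpha}$, such $\alpha$ exist for example when $a$ depends only on its middle variable and has different limits at $\pm\infty$.

{\it Note.} Our hypotheses on $a$ and on the initial law are stronger than those of \cite{Sav}. We make no statement after a possible loss of regularity in (\ref{pde}), and we do not prove tightness of $\mathcal Y^N$ in path space. As in \cite{Sav}, the potential is quadratic.

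\medskip
{\bf Similar models.} The nongradient method is due to Varadhan \cite{Var}, and the gradient fourth-order model was treated by Bertini, Landim and Olla \cite{BLO}. Nonequilibrium fluctuations were obtained for gradient systems by Chang and Yau \cite{CY} and by Landim and Sethuraman \cite{LS}, and for weakly asymmetric exclusion by Jara and Menezes \cite{JM}. The published fluctuation theorems for nongradient systems that we know concern equilibrium, see Lu \cite{Lu} and the discussion in Gu, Mourrat and Nitzschner \cite{GMN}. Funaki, Gu and Wang \cite{FGW} proved a hydrodynamic limit for nongradient exclusion with a small polynomial rate. Pattern formation at time $\log N$ was established by De Masi, Pellegrinotti, Presutti and Vares \cite{DPPV} for a nonconservative system with stirring.

We borrow several ideas. Correcting local equilibrium by a sum of local functions goes back to Funaki, Uchiyama and Yau \cite{FUY}. Estimates weighted by the degree of a function appear in Landim, Olla and Varadhan \cite{LOV}. Antisymmetric flux correctors, and the use of a weak homogenization rate to obtain a sharp one, come from elliptic homogenization \cite{AKM,GO}. Gu and Yang \cite{GY} combined two-scale and chaos expansions for exclusion in equilibrium.

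\section{The Gaussian law of the slope process}

{\bf The covariance equation.} Put $\sA=D\hat aD$. If $\beta$ is replaced in (\ref{ou}) by a matrix $B(t)$, the covariance $1+Z$ satisfies
\begin{equation}\label{lyap}
\dot Z+\sA Z+Z\sA=-DB(1+Z)-(1+Z)B^TD\qquad\text{on }\HH .
\end{equation}
Write $|Z|_*=\|\Omega^{1/4}Z\|_\hs$.

\begin{lemma}\label{cov}
Suppose that $|\partial_t\hat a|$ and $\|B\Omega^{-1/4}\|$ are bounded. The following hold for $t\le1$, with constants depending on these bounds.
\begin{itemize}
\item[a)] $|Z(t)|_*\le C(t^{1/8}+t^{-5/16}\|Z(0)\|)$ and $\|Z(t)\|_\hs\le C(1+\|Z(0)\|_\hs)$. The mean of the process satisfies $|\Omega^{1/4}b(t)|\le Ct^{-1/16}|b(0)|$.
\item[b)] If $B'$ is a second such matrix and $Z'(0)=Z(0)$, then
$$\|Z(t)-Z'(t)\|_\hs\le C(1+\|Z(0)\|)\sup\|(B-B')\Omega^{-1/4}\| .$$
\item[c)] For small enough $c_0>0$, the bound $1+Z\ge c_0$ is preserved. If $Z(0)\le0$, then $Z(t)\le Ct^{1/8}$.
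\end{itemize}
\end{lemma}

\noindent{\bf Proof.} Let $U=U(t,r)$ be the propagator of $\dot v=-\sA v$. Along a solution,
$$\tfrac{d}{dt}|v|^2=-2v\cdot\sA v,\qquad \tfrac d{dt}(v\cdot\sA v)\le Cv\cdot\sA v .$$
So $\|\Omega^2U\|\le C(t-r)^{-1/2}$, and the same holds for $U^T$. Interpolating and splitting the time interval gives
$$\|\Omega^sU\Omega^{s'}\|\le C(t-r)^{-(s+s')/4},\qquad0\le s,s'\le2 .$$
Since $\|\Omega^{-1}\|_\hs\le C$, for $s\le1$ the Hilbert--Schmidt norm obeys this bound with $s+1$ in place of $s$.

In Duhamel's formula for (\ref{lyap}), the initial term has $|\cdot|_*$ norm at most $Ct^{-5/16}\|Z(0)\|$. The integrand consists of
$$UD\cdot B\Omega^{-1/4}\cdot\Omega^{1/4}(1+Z)U^T$$
and its transpose. Their $|\cdot|_*$ norms are at most
$$C\|B\Omega^{-1/4}\|\big((t-r)^{-7/8}+(t-r)^{-9/16}|Z(r)|_*\big).$$
Gronwall's lemma with a singular kernel gives the first bound in a). The integral term is then bounded, which gives the second. The same argument applies to the mean and to $Z-Z'$.

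For c), the matrix $1+Z-c_0$ solves a Lyapunov equation with source $2(1-c_0)\sA-c_0(DB+B^TD)$. This is nonnegative for small $c_0$, because $|Bv|\le C|Dv|$ on $\HH$. Finally, $Z(t)$ is monotone in $Z(0)$, and a) applies to $Z(0)=0$. \qed

\medskip
We often use the following consequence of Pinsker's inequality. For covariances bounded below by a positive constant,
\begin{equation}\label{pinsker}
\|\Ga(b,Z)-\Ga(b',Z')\|_{\rm TV}\le C(|b-b'|+\|Z-Z'\|_\hs),\qquad b-b'\in\HH .
\end{equation}

{\bf One time step.} Let $\Pi$ be the projection on the Fourier modes $0<|k|\le N^{1/500}$. We call $Z$ {\it $M$-admissible} if
$$Z=\Pi Z\Pi,\qquad 1/M\le1+Z\le1,\qquad\|Z\|_\hs\le M .$$

\begin{proposition}\label{step}
For every $M_1$ there is $t_0\in(0,1]$ such that the following holds for every $M$. Let $m$ and $\tilde m$ be profiles on $[0,t_0]$ that are bounded by $M_1$ in $C^6(\TT)$, with time derivatives bounded by $M_1$ in $C^2(\TT)$. Suppose that $\|\tilde m-m\|_{C^2}\le M_1N^{-1/3}$ and
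$$\partial_t\tilde m=-\partial_\theta^2\mathsf j,\qquad|\mathsf j-\hat a(\tilde m)(\partial_\theta^2\tilde m+E)|\le M_1N^{-2/3}.$$
Let $Z$ solve (\ref{lyap}) with the coefficients $\hat a$ and $B=\beta$ of $m$, and let $Z(0)$ be $M$-admissible. If $x(0)$ has law $\Ga(\tilde m^N(0),Z(0))$, then
$$\|\mathrm{Law}(x(t))-\Ga(\tilde m^N(t),Z(t))\|_{\rm TV}\le CN^{-1/20},\qquad t\le t_0 .$$
\end{proposition}

The proof occupies sections 4 and 5. To iterate the proposition, we transfer the excess variance to the profile after each step.

\begin{lemma}\label{split}
Under (\ref{init}) with $M\ge1$, the measure $\Ga(b,Z)$ is within $CN^{-1/2000}$ of a mixture $\EE\,\Ga(\zeta^N,Z')$. Here $Z'$ is $M$-admissible, and $\zeta$ is a Gaussian trigonometric polynomial with $\int\zeta=0$, centered if $b=0$. The covariance of $\sqrt N\zeta$ is bounded on $L^2(\TT)$, and $\|\zeta\|_{H^8}\le N^{-12/25}$ outside an event of probability $CN^{-1/500}$.
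\end{lemma}

\noindent{\bf Proof.} By (\ref{pinsker}) we may replace $b$ and $Z$ by $\Pi b$ and $\Pi Z\Pi$. Decompose $\Pi Z\Pi=Z_+-Z_-$ into its positive and negative parts. Take $Z'=-Z_-$, and take $\zeta$ of degree at most $N^{1/500}$ such that $\zeta^N$ has mean $\Pi b$ and covariance $Z_+$. Then $\EE|\zeta^N|^2\le CN^{1/500}$ and $\|\zeta\|_{H^8}\le CN^{-1/2+8/500}|\zeta^N|$. Markov's inequality finishes the proof. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Take $c=10^{-4}$ and $t_n=nt_0$. We show by induction that the laws of $x(t_n)$ and of $m^N(t_n)+\bar y(t_n)$ are both within $C(n+1)N^{-1/2000}$ of a mixture
\begin{equation}\label{mix}
\EE\,\Ga\big(m^N(t_n)+\zeta_n^N,Z_n\big),\qquad\zeta_n=\sum_{k\le n}\mathcal U(t_n,t_k)\zeta^{(k)} .
\end{equation}
Here $\mathcal U$ is the propagator of (\ref{lin}), the $\zeta^{(k)}$ are independent polynomials as in Lemma \ref{split}, and the $Z_n$ are admissible with a common constant. The case $n=0$ is Lemma \ref{split}.

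Let $\zeta(t)=\mathcal U(t,t_n)\zeta_n$ for $t\in[t_n,t_{n+1}]$. Outside the exceptional events of Lemma \ref{split},
$$\|\zeta(t)\|_{H^8}\le CN^{c+1/8-12/25}\le N^{-1/3}.$$
By Taylor's formula, $\tilde m=m+\zeta$ satisfies the hypotheses of Proposition \ref{step}. So the slope process takes the corresponding component of (\ref{mix}) to within $CN^{-1/20}$ of $\Ga(m^N(t)+\zeta^N(t),Z(t))$.

The linear process takes this component to a Gaussian measure with the same covariance. The vector $\zeta^N(t)$ solves (\ref{ou}) without noise, up to a term $D\varepsilon$ with $|\varepsilon|\le CN^{-3/2}$. By the energy estimate the two means differ by $O(N^{-3/2})$, and (\ref{pinsker}) applies.

By Lemma \ref{cov}, $|Z(t_{n+1})|_*$ is bounded above and $1+Z(t_{n+1})$ is bounded below, uniformly in $n$. Lemma \ref{split} now produces $\zeta^{(n+1)}$ and $Z_{n+1}$. Markov kernels contract total variation, so the errors add. This completes the induction and also covers the intermediate times. The total error is at most $CN^{c-1/2000}$. \qed

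\medskip
\noindent{\bf Proof of Corollary \ref{clt}.} Replacing $m(t,i/N)$ by $m_i^N(t)$ changes $\mathcal Y^N_t(\phi)$ by $o(1)$. For the linear process the corollary follows by pairing (\ref{ou}) with smooth solutions of the adjoint of (\ref{lin}). The drift then tends to zero, and the covariances of the martingales converge.

The class (\ref{init}) is preserved, with a new $M$, by the linear process over any fixed time, by Lemma \ref{cov}. It is also preserved by multiplication by $\exp(-(\mathcal Y^N(\phi)-z)^2)$ followed by normalization, since this is a rank one change of the covariance and the mean. We can thus apply Theorem \ref{main} successively at any times $s_1\le\dots\le s_n$. It shows that
$$\EE\prod_k\exp\big(-(\mathcal Y^N_{s_k}(\phi_k)-z_k)^2\big)$$
has the same limit for both processes. Up to a constant, this is the density at $z$ of $(\mathcal Y^N_{s_k}(\phi_k))_k$ plus an independent Gaussian vector. Scheff\'e's lemma and characteristic functions give the result. \qed

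\section{An approximate solution of the forward equation}

{\it Note on notations.} The variables $y_i$ are standard Gaussian, indexed by $\ZZ$ or $\ZZ/N\ZZ$, and $X_i,X_i^*$ now act on $y$. We write $\cH_n$ for the $n$-th Wiener chaos, $P_n$ for the projection on it, and $\cN$ for the number operator. The meaning of $\cH_{\ge n}$ and $P_{\ge n}$ is the obvious one. A {\it field} is a family $F=(F_j)$ of functions, with $\|F\|^2=\sum\av{F_j^2}$. The same norm is used for matrices of functions. We put
$$Xu=(X_ju),\qquad X^*F=\sum X_j^*F_j,\qquad(\nabla F)_j=F_{j+1}-F_j .$$
A function {\it lives in} a box $[p,p']$ if it depends only on $y_p,\dots,y_{p'}$. For a field or a matrix we also require that its entries vanish unless all indices lie strictly between $p$ and $p'$.

Given a large scale $\ell$, we write $F\prec w$ if
$$\|(1+\cN)^pF\|\le C_{p,\e}\,\ell^\e w\qquad\text{for all }p\text{ and all }\e>0 .$$
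If $F$ depends on the parameter $\alpha$, we require this for every $\alpha$-derivative of $F$, uniformly in $\alpha\in\RR$. By Sobolev's inequality, a supremum over a unit interval of $\alpha$ may then be taken inside a sum of squares. Multiplication by $a_j$ preserves the relation $\prec$. Multiplication by an affine function $G$ multiplies $w$ by $\|G\|$.

\medskip
{\bf The correctors.} Put $r=r(\ell)=\lceil\ell\log^6\ell\rceil$. The next proposition is proved in section 5.

\begin{proposition}\label{corr}
For large $\ell$ and every $\alpha$ there are a function $\chi\in\cH_{\ge2}$, a deterministic field $\kappa$, a field $K$ of mean zero and an antisymmetric matrix $S$, all living in $[-r,r]$, such that
\begin{equation}\label{fd}
a_j^\alpha(\delta_{j0}+X_j\chi)=\kappa_j+K_j+\sum_kX_k^*S_{jk}.
\end{equation}
They satisfy the following bounds.
\begin{itemize}
\item[a)] $\chi,S\prec\ell$, \ $K\prec\ell^{-1}$, \ $\Delta K\prec\ell^{-3}$, \ $\big((1+|j|)X_j\chi\big)_j\prec1$, and $\sum_j\kappa_j-\hat a(\alpha)\prec\ell^{-1}$.
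\item[b)] Write $K_j=\sum_l\mathsf k(j,l)y_l+K_j'$ with $K'_j\in\cH_{\ge2}$. Then $K'\prec\ell^{-3/2}$ and $\sum_{j,l}\mathsf k(j,l)-\hat a'(\alpha)\prec\ell^{-1/2}$.
\end{itemize}
\end{proposition}

We need an elementary orthogonality estimate. Let $\La_I$ be boxes that cover each site at most $n$ times. Suppose that $F_I$ has zero conditional expectation given the variables outside $\La_I$. Then
\begin{equation}\label{orth}
\Big\|\sum_IF_I\Big\|^2\le n\sum_I\|\cN^{1/2}F_I\|^2 .
\end{equation}
Indeed, a Hermite monomial of degree $d$ occurs in at most $nd$ of the $F_I$.

Now let $(\alpha_i)$ satisfy $|\alpha_{i+1}-\alpha_i|\le\eta\le1/(4r)$. On the circle assume also $N\ge10r$. Let $a_j=a(y_{j-1}+\alpha_{j-1},y_j+\alpha_j,y_{j+1}+\alpha_{j+1})$. We denote by $\chi_i,\kappa_{j,i},K_{j,i},S_{jk,i}$ the objects of Proposition \ref{corr} with parameter $\alpha_i$, translated to the site $i$.

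\begin{lemma}\label{two}
Let $G$ be a field of affine functions. Put $\Theta=\sum_i\chi_iG_i$ and $\Sigma_{jk}=\sum_iS_{jk,i}G_i$. Then
$$a_j(G_j+X_j\Theta)=\hat a(\alpha_j)G_j+\sum_iK_{j,i}G_i+\sum_kX_k^*\Sigma_{jk}+\varrho_j ,$$
where $\Theta,\Sigma\prec\ell^{3/2}\|G\|$, \ $\sum_iK_{\cdot,i}G_i\prec\ell^{-1/2}\|G\|$, and
$$\varrho\prec(\ell^{-1}+\eta\ell^{1/2})\|G\|+\ell^{1/2}\|\nabla G\|+\ell^{3/2}\|XG\| .$$
Only (\ref{fd}) and part a) of Proposition \ref{corr} are used.
\end{lemma}

\noindent{\bf Proof.} Multiply the translates of (\ref{fd}) by $G_i$ and sum. Since $GX_k^*S=X_k^*(GS)+SX_kG$, the identity holds with
\begin{align*}
\varrho_j={}&\Big[\sum_i\kappa_{j,i}G_i-\hat a(\alpha_j)G_j\Big]+\sum_i(a_j-a_j^{\alpha_i})(\delta_{ji}+X_j\chi_i)G_i\\
&+\sum_{i,k}S_{jk,i}X_kG_i+a_j\sum_i\chi_iX_jG_i .
\end{align*}
If $F_{j,i}=0$ for $|i-j|\ge r$, then
\begin{equation}\label{cs}
\sum_j\Big\|\sum_iF_{j,i}\Big\|^2\le2r\sum_{i,j}\|F_{j,i}\|^2 .
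\end{equation}
This bounds $\Sigma$, the sum containing $K$, and the third term of $\varrho$. It also bounds the second term, because $a_j-a_j^{\alpha_i}$ and its derivatives are $O(\eta(1+|i-j|))$.

In the first term, we have $((1+|j|)\kappa_j)_j\prec1$ by taking expectations in (\ref{fd}). Replacing the parameter $\alpha_i$ by $\alpha_j$ therefore costs $\eta\ell^{1/2}\|G\|$. Replacing $G_i$ by $G_j$ then costs $\ell^{1/2}\|\nabla G\|$, by the Cauchy--Schwarz inequality with weights $|i-j|$. What remains is $\prec\ell^{-1}\|G\|$.

The last term and $\Theta$ are bounded by (\ref{orth}). It applies because $\chi_i$ is orthogonal to all affine functions. \qed

\medskip
{\bf The forward equation.} We turn to Proposition \ref{step}. Take $\ell=N^{3/5}$ and $\alpha_i=\tilde m_i^N(t)$, so that $\eta=C/N$. Put
$$e_i=(\Delta\tilde m^N)_i+N^{-2}E(t,i/N),\qquad c_i=N^{-2}\mathsf j(t,i/N).$$
Then $\partial_t\tilde m^N=-N^4\Delta c$. Let $f$ be the density of $y=x(t)-\tilde m^N(t)$ with respect to $\nu=\Ga(0,0)$. It is the variational solution in $L^2(\nu)$ of
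\begin{equation}\label{fp}
\partial_tf=-N^4X^*\cJ(f),\qquad\cJ(f)=aXf+(ae-c)f .
\end{equation}
The $X_i$ are tangent to $\HH$. Sobolev's inequality in the variable $N^{-1/2}\sum y_i$ gives $\|F\|_{L^2(\nu)}\le C\|(1+\cN)^{1/2}F\|$. So all bounds of the form $\prec$ hold in $L^2(\nu)$.

\medskip
{\bf The Gaussian density.} Define a matrix $B$ by
$$(By)_j=N^2\sum_ie_i\,P_1K_{j,i}.$$
Each entry of $B$ receives at most $2r$ contributions. So Proposition \ref{corr} a) gives
\begin{equation}\label{Bbd}
\|B\|\prec1,\qquad\|B\|_\hs+\|\dot B\|_\hs\prec N^{1/5},\qquad\|DB\|_\hs\prec N .
\end{equation}
In the formula
$$(Bv)_j=\sum_{i,l}N^2e_i\,\mathsf k^{\alpha_i}(j-i,l-i)\,v_l$$
replace $e_i,\alpha_i,v_l$ by $e_j,\alpha_j,v_j$. The sum of $|\mathsf k|$ is $\prec1$, so the error is $\prec(\ell/N)|\Omega v|$ for $v\in\HH$. By part b) of the proposition, $\|(B-\beta)\Omega^{-1}\|\prec N^{-3/10}$. Interpolation with (\ref{Bbd}) gives
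\begin{equation}\label{Bbeta}
\|(B-\beta)\Omega^{-1/4}\|\prec N^{-3/40}.
\end{equation}
By Lemma \ref{cov} b) and (\ref{pinsker}), it suffices to prove the proposition with $Z$ solving (\ref{lyap}) for this $B$. We use that $Z$ from now on.

By Lemma \ref{cov}, $\|Z\|_\hs\le C$ and $1+Z\ge1/C$. Moreover $Z\le1/2000$ on $[0,t_0]$ if $t_0=t_0(M_1)$ is small. Let $\gamma=e^Q$ be the density of $\Ga(0,Z)$ with respect to $\nu$. Then
$$Q=\tfrac12y\cdot Yy-\tfrac12\log\det(1+Z),\qquad Y=Z(1+Z)^{-1}.$$
We extend $Y$ by zero on constants. If $z_k$ are the eigenvalues of $Z$, then
$$\int\gamma^pd\nu=\prod_k(1+z_k)^{-(p-1)/2}(1-(p-1)z_k)^{-1/2}.$$
Hence $\|\gamma\|_{L^{1000}(\nu)}\le C$. The forward equation of the linear process reads
\begin{equation}\label{gam}
\partial_t\gamma=-N^4X^*(\gamma\mathcal V),\qquad\mathcal V=\hat aXQ+N^{-2}By .
\end{equation}

We claim that, in Hilbert--Schmidt norm,
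\begin{equation}\label{Zreg}
\sup_t\|DZ\|+\|\dot Z\|_{L^2_t}\prec N^{1/5},\qquad\|D^2Z\|_{L^2_t}+\|D\dot Z\|_{L^2_t}\prec N .
\end{equation}
Put $H=B(1+Z)$, and let $(\cdot,\cdot)$ be the Hilbert--Schmidt product. By (\ref{Bbd}),
$$\|H\|\prec N^{1/5},\qquad\|DH\|\prec N,\qquad\|\dot H\|\prec N^{1/5}+\|\dot Z\| .$$
Pairing (\ref{lyap}) with $Z$ gives $\|DZ\|_{L^2_t}\prec N^{1/5}$. Pairing it with $\dot Z$ gives
$$\|\dot Z\|^2+\frac d{dt}(\hat aDZ+2H,DZ)=(\partial_t\hat a\,DZ+2\dot H,DZ).$$
Since $Z(0)=\Pi Z(0)\Pi$, the first bound of (\ref{Zreg}) follows.

Next, $\|\sA Z\|\le\|\sA Z+Z\sA\|$ because $\sA\ge0$. The product rule gives $\|D^2Z\|\le C\|\sA Z\|+C\|DZ\|$. So the equation bounds $D^2Z$. Finally, differentiate (\ref{lyap}) in time and pair with $\dot Z$:
$$\tfrac12\tfrac d{dt}\|\dot Z\|^2+2(\hat aD\dot Z,D\dot Z)=-2(\partial_t\hat a\,DZ+\dot H,D\dot Z).$$
As $\|\dot Z(0)\|\prec N$, this proves (\ref{Zreg}).

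The same bounds hold for $Y$, since $\dot Y=(1-Y)\dot Z(1-Y)$. Put $G=e+XQ=e+\Delta Yy$. Uniformly in time,
\begin{equation}\label{G1}
\|G\|\prec N^{-3/2},\qquad\|XQ\|\prec N^{-9/5}.
\end{equation}
In $L^2$ of time,
\begin{equation}\label{G2}
\|XG\|\prec N^{-3},\quad\|\nabla G\|\prec N^{-12/5},\quad\|\dot G\|\prec N^{-1},\quad\|\dot Q\|_{L^2(\nu)}\prec N^{1/5}.
\end{equation}
Here we used $\|\Delta Y\Delta\|_\hs\le\|\Delta^2Y\|_\hs$ and $\|\nabla\Delta Y\|_\hs^2\le\|\Delta Y\|_\hs\|\Delta^2Y\|_\hs$. For $\dot Q$, note that its mean is $-\frac12\mathrm{tr}(Y(1-Y)\dot Z)$.

\medskip
{\bf Inserting the correctors.} Apply Lemma \ref{two} to $G$. Then $\Theta,\Sigma\prec N^{-3/5}$. The bound on $\Theta$ in that lemma applies equally to $\dot\Theta$, and gives $\dot\Theta\prec N^{-1/10}$ in $L^2$ of time. Put $\mathcal W=aG-c-\mathcal V$, so that $\cJ(\gamma)=\gamma(\mathcal V+\mathcal W)$. All moments of $|\mathcal W|$ are $\prec N^{-3/2}$. The lemma gives
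$$\mathcal W_j+a_jX_j\Theta=\sum_kX_k^*\Sigma_{jk}+\varrho_j',$$
where
$$\varrho'=\varrho+(\hat a(\alpha)e-c)+(\hat a(\alpha)-\hat a)XQ+\sum_iK'_{\cdot,i}e_i+\sum_iK_{\cdot,i}X_iQ .$$
Each of the five terms is $\prec N^{-21/10}$ in $L^2$ of time. For the first and last this follows from Lemma \ref{two}, (\ref{G1}) and (\ref{G2}). For the second and third it follows from the hypotheses on $\tilde m$. For the fourth use (\ref{cs}) and $K'\prec\ell^{-3/2}$.

We only have $L^2$ bounds for these errors, so we truncate $\gamma$. Let $\tilde\gamma=\omega(\gamma)$, where $\omega$ is smooth, concave and nondecreasing, equals the identity on $[0,N^{1/50}]$, and is at most $2N^{1/50}$. Then $0\le\gamma\omega'(\gamma)\le\tilde\gamma\le\gamma$. Our approximate solution is
$$\psi=\gamma+\tilde\gamma\,\Theta .$$
Its current is $\cJ_j(\psi)=\gamma\mathcal V_j+\sum_kX_k^*(\tilde\gamma\Sigma_{jk})+\rho_j$, with
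$$\rho=(\gamma-\tilde\gamma)\mathcal W+\tilde\gamma\varrho'+\Sigma X\tilde\gamma+\Theta\cJ(\tilde\gamma).$$
The operators $X_j^*$ commute and $\Sigma$ is antisymmetric. So (\ref{gam}) yields
\begin{equation}\label{psi}
\partial_t\psi=-N^4X^*(\cJ(\psi)-\rho)+\mathsf s,\qquad\mathsf s=\partial_t(\tilde\gamma\Theta).
\end{equation}
The last three terms of $\rho$ are bounded by $\tilde\gamma$ times a quantity that is $\prec N^{-21/10}$. For the first term, $\|\gamma\mathbf 1_{\gamma>N^{1/50}}\|_{L^2(\nu)}\le CN^{-9}$. Therefore
\begin{equation}\label{err}
N^4\int_0^{t_0}\!\!\int\frac{|\rho|^2}\gamma\,d\nu\,dt\prec N^{-9/50},\qquad\int_0^{t_0}\|\mathsf s\|_{L^1(\nu)}dt\prec N^{-2/25}.
\end{equation}
Also $\{\psi\le\gamma/2\}\subset\{|\Theta|\ge1/2\}$, and this event has probability $\prec N^{-6/5}$. H\"older's inequality gives
\begin{equation}\label{err2}
N^4\int_{\psi\le\gamma/2}\gamma|\mathcal W|^2d\nu\prec N^{1-(6/5)(1-1/500)}\le N^{-9/50}.
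\end{equation}

{\bf The estimate in $L^1$.} Let $\phi$ be smooth and convex, with $\phi=1/4$ on $(-\infty,0]$ and $\phi(s)=s$ for $s\ge1/2$. With $h=N^{-9/100}$ put
$$F(z,v,g)=\big(z^2+h^2g^2\phi(v/g)^2\big)^{1/2},\qquad g>0 .$$
This function is convex and homogeneous of degree one. Its gradient is bounded and its Hessian is at most $C/(hg)$. It does not depend on $g$ where $v>g/2$.

For $\e>0$ let $u=(f-\psi,\psi,\gamma+\e)$. By (\ref{fp}), (\ref{gam}) and (\ref{psi}),
$$\partial_tu=-N^4X^*(\cJ(u)-\mathbf r)+(-\mathsf s,\mathsf s,0),\qquad\mathbf r=\big(-\rho,\ \rho,\ \gamma\mathcal W+\e(ae-c)\big).$$
Homogeneity gives $F''(u)u=0$, so the large drift $ae-c$ in $\cJ$ drops out of the chain rule:
\begin{align*}
\frac d{dt}\int F(u)d\nu&\le-N^4\sum_j\int F''(u)[X_ju,a_jX_ju-\mathbf r_j]\,d\nu+C\|\mathsf s\|_{L^1}\\
&\le\frac{N^4}{4a_*}\sum_j\int F''(u)[\mathbf r_j,\mathbf r_j]\,d\nu+C\|\mathsf s\|_{L^1}.
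\end{align*}
Integrate in time, let $\e\to0$, and use (\ref{err}) and (\ref{err2}). Since $f(0)=\gamma(0)$ and $\|\psi-\gamma\|_{L^1}\prec N^{-1/2}$, we obtain
$$\|f(t)-\gamma(t)\|_{L^1(\nu)}\prec h+h^{-1}N^{-9/50}+N^{-2/25}\prec N^{-2/25}.$$
This proves Proposition \ref{step}. \qed

\section{Computation of the correctors}

We now prove Proposition \ref{corr}. We work on $\ZZ$, write $a_j=a_j^\alpha$, and put $\lambda=\ell^{-4}$. Constants are uniform in $\alpha$. A quantity is {\it negligible} if it is $\prec\ell^{-k}$ for every $k$.

Suppose that $F\prec\ell^{C}$ for some $C$, and that $\|F\|\le C_\e\ell^{s+\e}$ for all $\e>0$. Then $F\prec\ell^s$, by interpolation in $\cN$ and in $\alpha$. All the objects below satisfy the first condition, so it is enough to estimate their $L^2$ norms.

\medskip
{\bf Fields in a box.}

\begin{lemma}\label{box}
Let the field $F$ live in a box $\La$.
\begin{itemize}
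\item[a)] There is a field $K$ living in $\La$, with $X^*K=X^*F$, such that
$$\|\Delta K\|\le\|X^*F\|,\qquad\|K\|\le C|\La|^2\|X^*F\| .$$
The map $F\mapsto K$ is linear and commutes with $\cN$.
\item[b)] If $X^*F=0$, then $F_j=\sum_kX_k^*S_{jk}$ for an antisymmetric $S$ living in $\La$, with $\|S\|\le C|\La|^2\|F\|$. The map $F\mapsto S$ is linear and lowers the degree by one.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.} Let $v_j=\Delta\delta_j$ for $j$ interior to $\La$. The Dirichlet Poincar\'e inequality gives $|\sum c_jv_j|\ge|c|/(C|\La|^2)$. Let $X_j^\#$ be the derivatives along the dual basis of the span of the $v_j$. Then $[X_j^\#,X_k^*]=\delta_{jk}$, and $\cN_\La=\sum X_j^*X_j^\#$ is the number operator in the directions of this span.

For a), take $K_j=X_j^\#\cN_\La^{-1}X^*F$. Then $\Delta K=\sum K_jv_j$ is the Euclidean gradient of $\cN_\La^{-1}X^*F$ in those directions, which gives both bounds.

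For b), take $U_j=(1+\cN_\La)^{-1}F_j$ and $S_{jk}=X_k^\#U_j-X_j^\#U_k$. We have $X^*U=\cN_\La^{-1}X^*F=0$. Hence $\sum_kX_k^*S_{jk}=(\cN_\La+1)U_j=F_j$. The bound follows as in a). \qed

\medskip
{\bf The resolvent.} Let $L_0=X^*X$. On kernels in $\cH_n$ it acts as the sum of $\Delta^2$ over the $n$ variables. On fields let $L_1=L_0+\Delta^2$, where $\Delta$ acts on the index. Then $XL_0=L_1X$. It follows that $XX^*$ commutes with $L_1$ and that $XX^*\le L_1$.

On $\cH_{\ge2}$ put $L=P_{\ge2}X^*aX$ and $R_\lambda=(\lambda+L)^{-1}$. On mean-zero fields put $\st=P_{\ge1}(1-a)$ and $T_\lambda=X(\lambda+L_0)^{-1}X^*$. Then $L=L_0-X^*\st X$, $\|\st\|\le1-a_*$ and $\|T_\lambda\|\le1$. So
\begin{equation}\label{neu}
R_\lambda X^*F=(\lambda+L_0)^{-1}X^*\sum_{n\ge0}(\st T_\lambda)^nF .
\end{equation}
The operator $T_\lambda$ commutes with $\cN$. By Leibniz's rule, $\st$ is still a strict contraction for the norm $(\sum_{n\le p}\e^{2n}\|\partial^nF\|^2)^{1/2}$ if $\e=\e(p)$ is small. Here $\partial^nF$ is the tensor of all $n$-th derivatives in $y$. Thus the series and its $\alpha$-derivatives converge geometrically in all these norms. With $b_j=a_j-\av{a_j}$, the function
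$$u_\ell=R_\lambda X_0^*b_0$$
therefore satisfies $u_\ell\prec\ell^2$ and $Xu_\ell\prec1$.

The symbol of $\Delta^2$ satisfies $\mathrm{Re}\,16\sin^4((p+is)/2)\ge-Cs^4$ for $|s|\le1$. So the part of $e^{-t\Delta^2}$ that leads from a box to the sites at distance $d$ or more has norm at most $2e^{-sd+Cs^4t}$. For the $n$-th tensor power this bound is multiplied by at most $\sqrt n$. Take $s$ to be a small multiple of $1/\ell$ and integrate against $e^{-\lambda t}$. We find that if $F$ lives in a box, then $T_\lambda F$ and $(\lambda+L_0)^{-1}X^*F$ live in the box enlarged by $d$, up to an error
\begin{equation}\label{loc}
C\ell^4e^{-d/C\ell}\|(1+\cN)^2F\| .
\end{equation}
The operator $\st$ preserves boxes. Keep $\log^2\ell$ terms of (\ref{neu}) and take $d=\ell\log^2\ell$. This shows that
$$\chi=\chi^{(\ell)}=-\EE[u_\ell\mid y_j,\ |j|\le r-2]$$
differs from $-u_\ell$ by a negligible amount.

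Put $V_j=a_j(\delta_{j0}+X_j\chi)$ and $\kappa_j=\av{V_j}$. Let $K$ be given by Lemma \ref{box} a) for the field $V-\kappa$ in $[-r,r]$. Up to negligible errors,
\begin{equation}\label{res}
X^*K=X^*(V-\kappa)=-\lambda\chi=\lambda u_\ell .
\end{equation}
Write $\xi=\xi_\chi$ and $\bar a_\ell=\sum_j\kappa_j=\av{a_0(1+\xi)}$. By translation invariance, $\av{a_0(1+\xi)\xi}=\sum_i\av{\tau_i\chi\,X^*V}$. So, up to a negligible error,
\begin{equation}\label{abar}
\bar a_\ell=\av{a_0(1+\xi)^2}+\lambda\sum_i\av{\chi\,\tau_i\chi}.
\end{equation}
The last sum is nonnegative. Hence $\bar a_\ell\ge a_*/2$ for large $\ell$.

\medskip
{\bf Small frequencies.} Define $q_\lambda(F)^2=\sum_j\av{F_j\,(\lambda(\lambda+L_1)^{-1}F)_j}$. Since $XX^*\le L_1$, we have
\begin{equation}\label{q1}
\lambda^{1/2}\|(\lambda+L_0)^{-1}X^*F\|\le q_\lambda(F),\qquad\|(T_\mu-T_\lambda)F\|\le q_\lambda(F)\quad(\mu\le\lambda).
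\end{equation}
A field of degree $n$ is a kernel in $n+1$ lattice variables, counting the index. Suppose that $F$ lives in a box of length $w$ and has entries in $\cH_{\ge d-1}$, where $d=2$ or $3$. Keep only $d$ of the variables in $L_1$, and bound the Fourier transform in them by the Cauchy--Schwarz inequality. Since $\int_{\RR^d}\lambda(\lambda+|p|^4)^{-1}dp=C\ell^{-d}$, we get
\begin{equation}\label{q2}
q_\lambda(F)\le C(w/\ell)^{d/2}\|F\| .
\end{equation}
Suppose instead that $F$ has mean zero and that its kernels vanish on configurations of diameter larger than $w$. Using one variable with the others fixed gives (\ref{q2}) with $d=1$.

\begin{lemma}\label{seed}
Let $I$ be an interval of length at most $\ell$, and let $\chi_I=\sum_{i\in I}\tau_i\chi$. Then
$$\lambda^{1/2}\|\chi_I\|\le Ce^{-\sqrt{\log\ell}/C}\,\ell^{1/2}.$$
\end{lemma}

\noindent{\bf Proof.} Let $F_0=b\mathbf 1_I$, so that $\|F_0\|\le C\ell^{1/2}$. Up to a negligible error, $\chi_I=-R_\lambda X^*F_0$. Put $A=e^{\sqrt{\log\ell}}$ and $\mu_n=A^{-4n}$. Define $F_n=\st T_{\mu_n}F_{n-1}$ for $n\le n_0=\frac12\sqrt{\log\ell}$.

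Apply (\ref{loc}) to the contribution of each site of $I$. Up to a negligible error, $F_n$ is supported on configurations of diameter $CA^n\log^2\ell$. So (\ref{q1}) and (\ref{q2}) with $d=1$ give
$$\|(T_\lambda-T_{\mu_{n+1}})F_n\|+q_\lambda(F_n)\le CA^{-1/2}\ell^{1/2}\log\ell .$$
By induction, $\|(\st T_\lambda)^nF_0-F_n\|$ is at most $n$ times this bound. Insert these estimates in (\ref{neu}) and use (\ref{q1}). The terms with $n>n_0$ contribute at most $C(1-a_*)^{n_0}\ell^{1/2}$. \qed

\medskip
{\bf A first comparison with constant mobility.}

\begin{lemma}\label{hom}
Let $\rho=\lfloor\ell^{1/100}\rfloor$ and $\bar a=\bar a_\rho$. If $h\in\cH_{\ge2}$ has degree at most $\rho$, then
$$\lambda\|R_\lambda h-(\lambda+\bar aL_0)^{-1}h\|\le Ce^{-\sqrt{\log\ell}/C}\|h\| .$$
\end{lemma}

\noindent{\bf Proof.} Normalize $\|h\|=\lambda^{1/2}$ and put $g=(\lambda+\bar aL_0)^{-1}h$. Then $\|Xg\|\le C$, and $\|\Delta Xg\|^2+\|XXg\|^2=\|L_0g\|^2\le C\ell^{-4}$. Use also the inequality $\sup_k|v_k|^2\le C(\ell^{-1}|v|^2+\ell^3|\Delta v|^2)$. We get
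\begin{equation}\label{smooth}
\|\nabla Xg\|^2\le C\ell^{-2},\qquad\|XXg\|^2\le C\ell^{-4},\qquad\sum_j\sup_k\|\partial_kX_jg\|^2\le C\rho/\ell .
\end{equation}

Partition $\ZZ$ into intervals $I$ of length $\rho$. Let $\chi_I,V_I,\kappa_I$ be the sums over $I$ of the translates of $\chi,V,\kappa$, taken at scale $\rho$. They live in boxes $\La_I$ of length at most $3r(\rho)$, which cover each site at most $C\log^6\rho$ times. We have $\sum_I\kappa_I=\bar a$, $\|(1+\cN)\chi_I\|\le C\rho^4$ and $\|\kappa_I\|\le C\rho^2$. By (\ref{res}) and Lemmas \ref{box} and \ref{seed}, there are fields $K_I$ living in $\La_I$ such that
$$X^*V_I=X^*(\kappa_I+K_I),\qquad\|K_I\|\le Ce^{-\sqrt{\log\ell}/C}\rho^{1/2}.$$

Let $i$ be the left end of $I$. Let $G_I$ be the conditional expectation of $X_ig$ given the variables outside $\La_I$, and put $\tilde g=g+\sum\chi_IG_I$. Multiplication by $G_I$ commutes with $X^*$ on fields that live in $\La_I$. Hence $X^*aX\tilde g=\bar aL_0g+X^*\varrho$, where
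$$\varrho=a\Big(Xg-\sum_I\mathbf 1_IG_I\Big)+\sum_I\kappa_I(G_I-Xg)+\sum_IG_IK_I+a\sum_I\chi_IXG_I .$$
The Gaussian Poincar\'e inequality and (\ref{smooth}) give
$$\sum_I\sum_{j\in\La_I}\|X_jg-G_I\|^2\le C\rho^7/\ell .$$
This bounds the squared norms of the first two terms of $\varrho$ by $C\rho^{20}/\ell$. It also gives $\rho\sum\|G_I\|^2\le C$. Since $G_I$ and $K_I$ are independent, the third term has norm at most $Ce^{-\sqrt{\log\ell}/C}$.

For $j$ interior to $\La_I$ we have $X_jG_I=0$. Apart from four other values of $j$, the function $X_jG_I$ is a conditional expectation of $X_jX_ig$. So (\ref{smooth}) gives $\sum_I\|XG_I\|^2\le C\rho/\ell$. By (\ref{orth}) and independence, the squared norm of the last term is at most $C\rho^{20}/\ell$. In the same way $\|\tilde g-g\|\le C\rho^{10}$.

Finally, $\tilde g\in\cH_{\ge2}$ and $(\lambda+L)\tilde g=h+\lambda(\tilde g-g)+P_{\ge2}X^*\varrho$. The energy estimate gives
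\begin{equation}\label{energy}
\lambda^{1/2}\|\tilde g-R_\lambda h\|\le\lambda^{1/2}\|\tilde g-g\|+C\|\varrho\| ,
\end{equation}
and the lemma follows. \qed

\medskip
{\bf Iteration over scales.} Let $A=\exp((\log\ell)^{1/3})$, $\ell'=\ell/A$ and $\mu=\ell'^{-4}$. The resolvent identity reads
\begin{equation}\label{resid}
u_\ell=u_{\ell'}+(\mu-\lambda)R_\lambda u_{\ell'} .
\end{equation}
Let $v=P_{\ge d}u_{\ell'}$, with $d=2$ or $3$. By (\ref{res}) and Lemma \ref{box}, up to negligible errors, $\mu v=X^*F$ with $\|F\|\le Cr(\ell')^2\mu\|v\|$. The field $F$ lives in $[-r(\ell'),r(\ell')]$ and has entries in $\cH_{\ge d-1}$. The part of $v$ of degree above $\ell^{1/100}$ is negligible. So Lemma \ref{hom}, (\ref{q1}) and (\ref{q2}) give
\begin{equation}\label{iter}
\mu\|R_\lambda v\|\le C\big(A^{2-d/2}\log^{C}\ell+A^4e^{-\sqrt{\log\ell}/C}\big)\|v\|+C .
\end{equation}
The second term in the parentheses tends to zero. For $d=2$ we obtain $\|u_\ell\|\le CA\log^C\ell\,\|u_{\ell/A}\|+C$. For every $\e>0$ we have $C\log^C\ell\le A^\e/2$ when $\ell$ is large. Induction on $\ell$ therefore gives $u_\ell\prec\ell$.

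\medskip
\noindent{\bf Proof of Proposition \ref{corr} a).} We have shown that $\chi\prec\ell$. The bounds on $K$ and $\Delta K$ follow from (\ref{res}) and Lemma \ref{box}. Use (\ref{resid}) with $\ell'=\ell/2$, together with $\|XR_\lambda\|\le C\lambda^{-1/2}$. This gives $X(\chi^{(\ell)}-\chi^{(\ell/2)})\prec\ell^{-1}$, and this field lives in $[-r,r]$. Summing over dyadic scales,
\begin{equation}\label{weights}
\big((1+|j|)X_j\chi\big)_j\prec1,\qquad\sum_{j,l}|\av{y_lX_j\chi}|\le C_\e\ell^\e .
\end{equation}

The field $J^{(\ell)}=V-\kappa-K$ satisfies $X^*J^{(\ell)}=0$ and $J^{(\ell)}-J^{(\ell/2)}\prec\ell^{-1}$. Apply Lemma \ref{box} b) to each dyadic difference in its own box, and to $J^{(\ell)}$ at the last, bounded, scale. The sum is a matrix $S\prec\ell$ that satisfies (\ref{fd}).

Now sum the translates of (\ref{fd}):
\begin{equation}\label{stat}
a_0(1+\xi)=\bar a_\ell+\bar K+\sum_kX_k^*\bar S_{0k},\qquad\bar K=\sum_i\tau_{-i}K_i\prec\ell^{-1/2}.
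\end{equation}
Here $\bar S$ is antisymmetric and translation covariant. The last sum is orthogonal to every $\xi_g$. Indeed, translating the $k$-th term of $\sum_k\av{\bar S_{0k}X_k\xi_g}$ by $-k$ changes the sum into its negative. Hence
\begin{equation}\label{almost}
|\av{a_0(1+\xi)\zeta}|\le\|\bar K\|\,\|\zeta\|,\qquad\zeta\in\mathcal E .
\end{equation}
Taking $\zeta=\xi-\xi_*$ gives $\|\xi-\xi_*\|\le C\|\bar K\|$. So $\av{a_0(1+\xi)^2}-\hat a=\av{a_0(\xi-\xi_*)^2}\prec\ell^{-1}$. The last term of (\ref{abar}) is $\prec\ell^{-1}$ as well. Thus $\bar a_\ell-\hat a\prec\ell^{-1}$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{corr} b).} Lemma \ref{two} is now available. We first use it to show that
\begin{equation}\label{sharp}
\lambda\|P_{\ge3}R_\lambda h\|\le C_\e\ell^{-1/2+\e}\|h\|,\qquad h\in\cH_2 .
\end{equation}
Normalize $\|h\|=\lambda^{1/2}$. Put $g=(\lambda+\hat aL_0)^{-1}h$ and $G=Xg$. The bounds (\ref{smooth}) hold with $\rho=2$. By Lemma \ref{two} with $\eta=0$,
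$$X^*aX(g+\Theta)=\hat aL_0g+X^*\varrho'',\qquad\lambda^{1/2}\Theta,\ \varrho''\prec\ell^{-1/2}.$$
The function $\Theta$ has mean zero, and
$$X_jP_1\Theta=\sum_{i,l}\av{y_lX_j\chi_i}\,\partial_lG_i .$$
By (\ref{weights}), (\ref{smooth}) and Young's inequality, $XP_1\Theta\prec\ell^{-1/2}$. So (\ref{energy}) holds for $\tilde g=g+P_{\ge2}\Theta$ and $\varrho=\varrho''-aXP_1\Theta$. Since $P_{\ge3}g=0$, this proves (\ref{sharp}).

Let $z(\ell)=\sup_\alpha\|P_{\ge3}u_\ell\|$. In (\ref{resid}), apply (\ref{sharp}) to $P_2u_{\ell'}$, and apply (\ref{iter}) with $d=3$ to the rest. As $A^4\le C_\e\ell^\e$, we get
$$z(\ell)\le CA^{1/2}\log^C\ell\;z(\ell/A)+C_\e\ell^{1/2+\e}.$$
Induction gives $P_{\ge3}u_\ell\prec\ell^{1/2}$. By (\ref{res}) and Lemma \ref{box}, $K'\prec\ell^{-3/2}$.

It remains to identify $\bar{\mathsf k}=\sum\mathsf k(j,l)$. The operator $\bar\partial=\sum_l\partial_l$ commutes with $X_k$, $X_k^*$ and translations. Put $a'=\bar\partial a_0=\partial_\alpha a_0$ and $\xi'=\bar\partial\xi\in\mathcal E$. Applying $\bar\partial$ to (\ref{stat}) gives
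\begin{equation}\label{diff}
a'(1+\xi)+a_0\xi'=\bar{\mathsf k}+\bar\partial P_{\ge2}\bar K+\sum_kX_k^*\bar\partial\bar S_{0k}.
\end{equation}
The function $P_{\ge2}\bar K\prec\ell^{-1}$ depends on at most $4r+1$ variables. So $\bar\partial P_{\ge2}\bar K\prec\ell^{-1/2}$, and it has mean zero. The last sum is again orthogonal to $\mathcal E$.

Pairing (\ref{diff}) with $\xi'$ gives $\|\xi'\|\le C$. Pairing it with $1+\xi$ gives
$$\bar{\mathsf k}=\av{a'(1+\xi)^2}+\av{a_0(1+\xi)\xi'}+O(\ell^{-1/2+\e}).$$
The second term is $O(\ell^{-1/2+\e})$ by (\ref{almost}). The first is $\hat a'+O(\ell^{-1/2+\e})$, because $\|\xi-\xi_*\|\le C\|\bar K\|$. \qed

\section{Ripple formation in the model for electromigration}

We prove Theorem \ref{ripple}. In this section norms of profiles are taken in $H^8(\TT)$.

\medskip
{\bf The unstable solution.} Equation (\ref{pde}) has the form $\dot m+\mathcal A(m)m=\mathcal F(m)$. The operator $\mathcal A(m)=\partial_\theta^2\hat a(m)\partial_\theta^2:H^{10}\to H^6$ has maximal $L^2$ regularity. Both $\mathcal A(m)$ and $\mathcal F(m)\in H^6$ are smooth functions of $m\in H^8$. We use the standard consequence \cite[Chapter 5]{PS}: the equation defines a local semiflow $\Phi_t$ on $H^8$. Near any datum whose solution exists on $[0,t]$, the solution in $C([0,t];H^8)$ depends smoothly on the datum.

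Let $\mathcal L$ be the linearization at $\alpha$. On mean-zero functions $\|e^{t\mathcal L}\|=e^{\sigma t}$. For small mean-zero $v,v'$ and $t\le1$,
\begin{equation}\label{taylor}
\|\Phi_t(\alpha+v)-\Phi_t(\alpha+v')-e^{t\mathcal L}(v-v')\|\le C(\|v\|+\|v'\|)\|v-v'\| .
\end{equation}
Iterate this estimate. The error factors form a convergent product along a geometric progression. So $v\mapsto\Phi_t(\alpha+v)$ is $2e^{\sigma t}$-Lipschitz on the ball $\|v\|\le\e_1e^{-\sigma t}$, for a small $\e_1$ and all $t$.

For $s$ very negative, the functions $\Phi_{s+n}(\alpha+e^{-\sigma n}\cos q\theta)$, $n\ge-s$, thus have successive differences $O(e^{\sigma(s-n)})$. Their limit $\cR(s)$ is a solution that satisfies (\ref{ancient}). The Lipschitz bound gives uniqueness. We continue $\cR$ to its maximal time $s^*$.

Fix $s^\circ<s^*$ and $t_0\le1$. Let $s_n=s_0+nt_0\le s^\circ$. Suppose that profiles of mean $\alpha$ satisfy $m_{n+1}=\Phi_{t_0}m_n+\zeta^{(n+1)}$, and put
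$$\varpi=e^{-\sigma s_0}\|m_0-\cR(s_0)\|+\sum_{n\ge1}e^{-\sigma s_n}\|\zeta^{(n)}\| .$$
If $\varpi$ is small enough, then
\begin{equation}\label{shadow}
\|\Phi_tm_n-\cR(s_n+t)\|\le Ce^{\sigma s_n}\varpi\qquad(t\le t_0,\ s_n+t\le s^\circ),
\end{equation}
with $C$ independent of $s_0$. This follows by induction on $n$. While $s_n$ is below a fixed negative number, (\ref{taylor}) bounds the growth of the difference in one step by $e^{\sigma t_0}(1+Ce^{\sigma s_n})$. On the remaining bounded interval we use the Lipschitz dependence on the datum.

\medskip
{\bf The linear stage.} Fix $s$ and $s^\circ<s^*$. Choose $M_1$ to cover all solutions that stay within distance $1$ of $\{\cR(s'):s'\le s^\circ\}$ or of its translates. Let $t_0$ be given by Proposition \ref{step}, and let $t_*$ be the multiple of $t_0$ closest to $(\log N)/(10\sigma)$.

The hypotheses of Theorem \ref{main} hold for $m\equiv\alpha$ on $[0,t_*]$. So the law of $x(t_*)$, and that of $\alpha+\bar y(t_*)$, are within $o(1)$ of the mixture (\ref{mix}). Its random profile is
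$$\alpha+\zeta,\qquad\zeta=\sum_ke^{(t_*-t_k)\mathcal L}\zeta^{(k)} .$$
Let $\sigma'=\max(0,\max_{k\ge1,\,k\ne k_*}\sigma_k)<\sigma$. The covariances of the $\sqrt N\zeta^{(k)}$ are bounded. So the terms with $t_*-t_k\ge1$ contribute $O(N^{-1/2}e^{\sigma't_*}\log N)$ in probability to the modes other than $\pm k_*$. The remaining terms are $O(N^{-12/25})$. Hence
$$\zeta=N^{-1/2}e^{\sigma t_*}\big(\mathrm{Re}(z_Ne^{iq\theta})+o(1)\big)\quad\text{in probability},$$
for a complex random variable $z_N$.

Equation (\ref{ou}) is now diagonal in Fourier space. The variable $N^{-1/2}\sum_j\bar y_j(t_*)e^{-iqj/N}$ is a rotation invariant complex Gaussian, with second moment
$$e^{2\sigma t_*}\big(1+\hat a(\alpha)q^4/\sigma+o(1)\big).$$
In the mixture, the same Fourier coefficient equals $\frac12e^{\sigma t_*}z_N(1+o(1))$ plus a term of bounded variance. So $z_N$ converges in law to a rotation invariant variable of modulus $e^{\sigma\tau}$. Define $\tau_N$ and $\varphi_N$ by $z_N=e^{\sigma\tau_N+iq\varphi_N}$. By (\ref{ancient}),
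\begin{equation}\label{start}
e^{-\sigma s_0}\|\alpha+\zeta-\cR(s_0,\cdot+\varphi_N)\|\to0\quad\text{in probability},\qquad s_0=t_*-T_N+\tau_N .
\end{equation}

{\bf The nonlinear stage.} Consider the components of the mixture for which $-1/\e\le\tau_N\le s^\circ-s$ and the quantity in (\ref{start}) is small. Starting from $m_0=\alpha+\zeta$, alternate Proposition \ref{step} and Lemma \ref{split} as in section 3. This time take $\tilde m=m$ to be the exact solution $\Phi_tm_n$. We obtain random profiles
$$m_{n+1}=\Phi_{t_0}m_n+\zeta^{(n+1)},\qquad\|\zeta^{(n+1)}\|\le N^{-12/25},$$
together with admissible covariances. Each step costs $CN^{-1/2000}$ in total variation, and there are $O(\log N)$ steps.

Since $e^{\sigma s_0}\ge N^{-2/5}/C$, the increments add only $O(N^{-2/25})$ to $\varpi$. By (\ref{shadow}), the profiles stay in the region covered by $M_1$ up to time $T_N+s$. At that time they are within $o(1)$ of $\cR(s+\tau_N,\cdot+\varphi_N)$. Under a Gaussian measure with bounded covariance, the empirical distribution is within $o(1)$ of the profile in $H^{-1}$, in probability. Let $N\to\infty$, then $\e\to0$ and $s^\circ\uparrow s^*$. The portmanteau theorem gives the inequality in Theorem \ref{ripple}.

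\medskip
{\bf Mobilities close to a constant.} Let $v$ have mean zero and satisfy $\partial_\theta^2v=\cR-\alpha$. Up to a function of time alone,
$$\partial_tv+\partial_\theta^4v=(1-\hat a(\cR))\partial_\theta^4v-\hat a(\cR)E .$$
Suppose that $1-a_*\le\e_0$, with $\e_0$ small. Maximal $L^6$ regularity for $\partial_t+\partial_\theta^4$ then bounds $\partial_tv$ and $\partial_\theta^4v$ in $L^6$ on every bounded part of the interval of existence. By the parabolic Sobolev embedding, $\cR$ is uniformly H\"older continuous there. Schauder estimates \cite{Lun} for $\partial_tv=-\hat a(\cR)(\partial_\theta^4v+E)$, again up to a function of time, then bound all derivatives of $\cR$. Hence $s^*=\infty$. \qed

\begin{thebibliography}{99}

\bibitem{AKM} ARMSTRONG, S., KUUSI, T. and MOURRAT, J.-C. {\it Quantitative stochastic homogenization and large-scale regularity.} Springer, 2019.

\bibitem{BLO} BERTINI, L., LANDIM, C. and OLLA, S. Derivation of Cahn--Hilliard equations from Ginzburg--Landau models. {\it J. Statist. Phys.} {\bf 88} (1997), 365--381.

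\bibitem{CY} CHANG, C. C. and YAU, H. T. Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium. {\it Comm. Math. Phys.} {\bf 145} (1992), 209--234.

\bibitem{DPPV} DE MASI, A., PELLEGRINOTTI, A., PRESUTTI, E. and VARES, M. E. Spatial patterns when phases separate in an interacting particle system. {\it Ann. Probab.} {\bf 22} (1994), 334--371.

\bibitem{FGW} FUNAKI, T., GU, C. and WANG, H. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.

\bibitem{FUY} FUNAKI, T., UCHIYAMA, K. and YAU, H. T. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. {\it IMA Vol. Math. Appl.} {\bf 77} (1996), 1--40.

\bibitem{GO} GLORIA, A. and OTTO, F. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.

\bibitem{GMN} GU, C., MOURRAT, J.-C. and NITZSCHNER, M. Quantitative equilibrium fluctuations for interacting particle systems. arXiv:2401.10080.

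\bibitem{GY} GU, C. and YANG, L. Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes. arXiv:2509.20797.

\bibitem{JM} JARA, M. and MENEZES, O. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

\bibitem{KD} KRUG, J. and DOBBS, H. T. Current-induced faceting of crystal surfaces. {\it Phys. Rev. Lett.} {\bf 73} (1994), 1947--1950.

\bibitem{LOV} LANDIM, C., OLLA, S. and VARADHAN, S. R. S. Symmetric simple exclusion process: regularity of the self-diffusion coefficient. {\it Comm. Math. Phys.} {\bf 224} (2001), 307--321.

\bibitem{LS} LANDIM, C. and SETHURAMAN, S. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.

\bibitem{Lu} LU, S. Equilibrium fluctuations of a one-dimensional nongradient Ginzburg--Landau model. {\it Ann. Probab.} {\bf 22} (1994), 1252--1272.

\bibitem{Lun} LUNARDI, A. {\it Analytic semigroups and optimal regularity in parabolic problems.} Birkh\"auser, 1995.

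\bibitem{PS} PR\"USS, J. and SIMONETT, G. {\it Moving interfaces and quasilinear parabolic evolution equations.} Birkh\"auser, 2016.

\bibitem{Sav} SAVU, A. Hydrodynamic scaling limit of continuum solid-on-solid model. arXiv:math/0506001.

\bibitem{Var} VARADHAN, S. R. S. Nonlinear diffusion limit for a system with nearest neighbor interactions II. {\it Pitman Res. Notes Math.} {\bf 283} (1993), 75--128.

\end{thebibliography}

\end{document}
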